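\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\mO}{\mathcal O}
\newcommand{\fkp}{\mathfrak p}
\newcommand{\fka}{\mathfrak a}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\bD}{\mathbb D}
\newcommand{\ol}{\overline}
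\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\red}{red}

\begin{document}

\title[Vanishing cycles at arbitrary level]{Vanishing cycles and Deligne--Lusztig varieties\\ at arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yoshida expressed the cohomology of the Lubin--Tate space of level $\fkp$ through a Deligne--Lusztig variety. We prove the corresponding result at every level, for all moduli spaces of local shtukas with one leg of a group that splits over an unramified extension. It describes the part of the cohomology attached to any character of an unramified maximal torus that has a Howe factorization. The torus need not be elliptic, the character may be singular, and the isocrystal need not be basic. The proof is local.
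\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a finite extension $K$ of $\Q_p$, with ring of integers $\mO$, maximal ideal $\fkp=(\varpi)$, residue field $k=\mathbb F_q$ and inertia group $I_K$. Non-abelian Lubin--Tate theory describes the cohomology of the deformation spaces of formal $\mO$-modules, and it was established by global methods \cite{HT}. Yoshida \cite[Theorem 1.1]{Yo} gave a local account of its first layer. He showed that the deformation space $X$ of height $n$ and level $\fkp$ has the same alternating sum of cohomology groups as the Coxeter Deligne--Lusztig variety of $GL_n(k)$. He also showed that cuspidal representations and generic inertia characters lie in the middle degree, where the Deligne--Lusztig correspondence pairs them. We extend both assertions to all levels $\fkp^m$ and to general moduli spaces of local shtukas.

The setting is as follows. Let $\breve K$ be the completed maximal unramified extension of $K$, with Frobenius $\sigma$. Let $\Lambda$ be the ring of integers of a finite extension $E$ of $\Q_\ell$, where $\ell\ne p$. Let $G$ be a connected reductive group over $K$ and $T\subset G$ a maximal torus that splits over $\breve K$. Let $\theta$ be a smooth $\Lambda^\times$-valued character of the maximal compact subgroup of $T(K)$. \emph{We assume that $\theta$ has a Howe factorization} (Definition \ref{howe}). After enlarging $E$, this holds for every $\theta$ if $p$ does not divide the order of the Weyl group. It holds for every $p$ if $\theta$ has depth zero, or if $T$ is the elliptic unramified torus of $GL_n$.

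A cocharacter $\nu\in X_*(T)$ determines two objects. The first is the character
\[\chi_\nu=\theta\circ N_{K'/K}\circ\nu\circ{\rm rec}:I_K\longrightarrow\Lambda^\times .\]
Here $K'$ is an unramified splitting field of $T$, and ${\rm rec}:I_K\to\mO_{K'}^\times$ is the inverse of the Lubin--Tate character. The second is a smooth Deligne--Lusztig variety $DL_\nu$ over $\ol k$ with a rank one local system $\cL$ (Definition \ref{defDL}). It is attached to $(T,\theta)$ inside the $\sigma$-centralizer $G_{b_\nu}$ of $b_\nu=\nu(\varpi)$, and a parahoric subgroup $\mathsf P_\nu\subset G_{b_\nu}(K)$ acts on it. In depth zero it is the variety of \cite{DL}. For $b\in G(\breve K)$ put
\[R_\nu=R\Gamma(DL_\nu,\cL)[\dim DL_\nu],\qquad
\Pi_{b,\nu}=\begin{cases}\cInd_{\mathsf P_\nu}^{G_b(K)}R_\nu\,[-d_b]&\text{if $b$ is $\sigma$-conjugate to $b_\nu$,}\\0&\text{otherwise,}\end{cases}\]
where $d_b$ is the value of the sum of the positive roots on the dominant Newton point of $b$.

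Let $\cG$ be the parahoric model of $G$ with $\cG(\mO)=\mathsf P_0$. Let $\cM_b$ be the moduli space of $\cG$-shtukas with one leg framed by $b$, and $\cM_{b,m}$ its covering of level $\fkp^m$ \cite{SW}. Let $V$ be a representation of the dual group on a finite free $\Lambda$-module, with weight spaces $V(\nu)$ and Satake sheaf $\cS_V$. We study the complex of $G_b(K)\times I_K$-modules
\[H_b(V)=R\Gamma_c(\cM_b,\cS_V\otimes R_0)=R\Gamma_c(\cM_{b,m},\cS_V)\otimes^L_{\cG(\mO/\fkp^m)}R_0\qquad(m\gg0).\]
Call a root $\alpha$ \emph{singular} if $\chi_{\alpha^\vee}=1$. Call a character $\chi$ of $I_K$ \emph{generic} if every weight $\nu$ of $V$ with $\chi_\nu=\chi$ is orthogonal to all singular roots. This holds whenever there is only one such weight, because $\chi_{s_\alpha\nu}=\chi_\nu$ for singular $\alpha$. We write $\Ext^*$ for the alternating sum of the Ext groups over $G_b(K)$.

\begin{theorem}\label{main1}
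\begin{enumerate}
\item For every admissible representation $\pi$ of $G_b(K)$ over $E$ with an admissible $\Lambda$-lattice, we have
\[\Ext^*(H_b(V),\pi)=\sum_\nu\Ext^*\bigl(V(\nu)\otimes\Pi_{b,\nu}\otimes\chi_\nu,\ \pi\bigr)\]
in the Grothendieck group of finite-dimensional $I_K$-modules.
\item After inverting $\ell$, the complex $H_b(V)$ is a direct sum of generalized eigenspaces $H_b(V)_\chi$, where $\chi$ runs through the $\chi_\nu$. If $\chi$ is generic, then $H_b(V)_\chi$ has a finite filtration with graded pieces $V(\nu)\otimes\Pi_{b,\nu}\otimes\chi$, for the weights $\nu$ with $\chi_\nu=\chi$. In particular, if $\nu$ is the only such weight, then
\[H_b(V)_\chi\cong V(\nu)\otimes\Pi_{b,\nu}\otimes\chi .\]
\item Suppose that no root is singular. Then every $\chi$ is generic. After inverting $\ell$, the complex $H_b(V)$ is concentrated in degree $d_b$, and as a $G_b(K)$-module it is $\bigoplus_\nu V(\nu)\otimes\Pi_{b,\nu}$.
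\end{enumerate}
\end{theorem}

To recover Yoshida's theorem, take $\cG=GL_n$, $V$ standard, $b$ basic and $\theta$ of depth zero. Then $\cM_{b,1}$ is a disjoint union of copies of the generic fiber of $X$. As $(T,\theta)$ varies, the complexes $R_0$ span the rational Grothendieck group of $GL_n(k)$. For a weight $\nu$ of $V$, the element $b_\nu$ is basic only if $T$ is elliptic. In that case $DL_\nu$ is a point, and the $\chi_\nu$ are the $n$ Frobenius conjugates of $\theta$. So Theorem \ref{main1} specializes to the Poincar\'e dual of his statement.

Theorem \ref{main1} comes from an integral description of the vanishing cycles. In Section 3 we attach to $\theta$ a subgroup $J$ of the Witt vector loop group $LG$, and a category of sheaves that are equivariant for $J\times\sigma(J)$ against $\theta$. A functor $\Tr_b$ integrates such a sheaf over the affine Deligne--Lusztig varieties of $b$ in $LG/J$.

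\begin{theorem}\label{main2}
\begin{enumerate}
\item {\rm(Proposition \ref{trace})} There is a sheaf $\Psi_V$, independent of $b$, with $H_b(V)\cong\Tr_b(\Psi_V)$.
\item {\rm(Proposition \ref{filt})} Over $\Lambda$, it has a finite $I_K$-equivariant filtration with graded pieces $V(\nu)\otimes\cW_\nu\otimes\chi_\nu$. The $\cW_\nu$ are explicit sheaves built from varieties over $\ol k$, and do not depend on $V$.
\item {\rm(Section 5.3)} For $z\in(LG/L^+\cG)(\ol k)$, let $]z[\ \subset\cM_b$ be the tube over $z$. Let $Y_{z,\nu}$ be the variety of cosets $hJ\subset z$ with $h^{-1}b\sigma(h)\in Jb_\nu\sigma(J)$. In the Grothendieck group of ${\rm Stab}(z)\times I_K$-modules over $E$,
\[[R\Gamma_c(\,]z[\,,\cS_V\otimes R_0)]=\sum_\nu(-1)^{\dim DL_0+\langle2\rho,\nu\rangle}\,[V(\nu)\otimes R\Gamma_c(Y_{z,\nu},\cL)\otimes\chi_\nu].\]
\end{enumerate}
\end{theorem}

The closest earlier results are these. Dat \cite{Da} refined Yoshida's identity for $X$ to an isomorphism in each degree. Takaya \cite{Ta1,Ta2}, extending \cite{Yo} and \cite{BW}, constructed affinoids in basic local Shimura varieties. He deduced that certain supercuspidal representations \emph{occur} in the middle degree. (In \cite{Ta2} these need not come from unramified tori.) Hansen--Kaletha--Weinstein \cite{HKW} computed alternating sums for basic $b$, without the Galois action and modulo non-elliptic representations. Cotner--Feng \cite{CF} computed the Fargues--Scholze parameters of Yu's supercuspidal representations on inertia. In depth zero, Fu \cite{Fu}, following Eteve \cite{Et}, obtained a filtration of the mod $\ell$ cohomology by inertia characters. His result rests on two assumptions, versions of which are announced there as forthcoming work of Gleason--Yang--Zhu. Our theorems need no such assumptions, hold in every depth, and identify the graded pieces.

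Several ideas in the proof are borrowed. The filtration is a positive depth form of the Wakimoto filtration of Arkhipov--Bezrukavnikov \cite{AB}; see \cite{ALWY,Fu} for mixed characteristic. The comparison of tubes in $\cM_b$ with tubes in a local model is Gleason's \cite{Gl}. The functors $Z^\dagger$ and $Z^\sharp$ below are variants of functors from his theory of kimberlites, cf.\ \cite{GHILZ}. The functor $\Tr_b$ follows the formalism of \cite{Zh}. The groups $J$ are those of Roche \cite{Ro} and Yu \cite{Yu}, and Kamgarpour--Schedler \cite{KS} studied the corresponding sheaves for regular characters. The $DL_\nu$ are variants of the varieties of \cite{CS,Ni}. Their relation to Yu's construction, which we do not use, is worked out in \cite{Ni,LN}.

Unlike Yoshida, we construct no semistable model. Its place is taken by two vanishing arguments. An Artin--Schreier sheaf on an open disc disposes of the level structures that have no reduction (Section 4.1). The vanishing of the compactly supported cohomology of half-open annuli computes the constant terms of $\Psi_V$ (Section 5.1).

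We do not treat ramified tori or the action of Frobenius. For non-generic $\chi$ we obtain the filtration and the alternating sum, but not the individual cohomology groups.

\medskip
\noindent{\bf Notation.} A \emph{variety} is the perfection of a quasi-projective $\ol k$-scheme. We write $W$ for $\mO$-Witt vectors, $LG(R)=G(W(R)[1/\varpi])$, $L^+\cG(R)=\cG(W(R))$, and $a^\nu=\nu(a)$. Moy--Prasad groups $G_{y,e}$ are regarded as subgroups of $LG$. Functors on sheaves are derived, cohomology is geometric, and Tate twists are omitted. The pullback of a sheaf $\cF$ along a map $h\mapsto f(h)$ is written $\cF(f(h))$.

Complexes of sheaves and of representations are compatible systems over the rings $\Lambda/\ell^n$. To \emph{invert $\ell$} is to pass to the quotient by the objects killed by a power of $\ell$. If $\pi^\circ\subset\pi$ is an admissible lattice, we put
\[\Ext^i(H,\pi)=H^i\bigl(R\varprojlim\RHom_{G_b(K)}(H/\ell^n,\pi^\circ/\ell^n)\bigr)\otimes_\Lambda E.\]
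For $H=H_b(V)$ these are the usual Ext groups, by the finiteness theorem of \cite[IX.3]{FS}.

\section{The moduli spaces of shtukas}

We use v-sheaves on affinoid perfectoid spaces $\Spa(R,R^+)$ over $\ol k$. Formulas defining presheaves are to be sheafified. We use the six operations of \cite{Sc}, extended as in \cite[Theorem 3.4.11]{HM}. Thus $f_!$ exists, with base change and the projection formula, if it exists v-locally on the target and smooth-locally on the source. The letter $F$ denotes an algebraically closed perfectoid field, which we enlarge when convenient. Its residue field is $\kappa$, and we choose a section $\kappa\subset\mO_F$.

\subsection{Tubes}

For a variety $Z$ put
\[Z^\Diamond(R)=Z(R),\qquad Z^\dagger(R)=Z(R^\circ),\qquad Z^\sharp(R)=Z(R^\circ/R^{\circ\circ}).\]
Then $Z^\dagger$ is proper and closed in $Z^\Diamond$, and there is a reduction map $\red:Z^\dagger\to Z^\sharp$. For a constructible complex $\cF$ on $Z$ we have
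\begin{equation}\label{comp}
R\Gamma_c(Z^\Diamond,\cF)=R\Gamma_c(Z,\cF),\qquad R\Gamma_c(Z^\dagger,\cF)=R\Gamma(Z,\cF).
\end{equation}
The first equality is \cite[\S27]{Sc}. The second is Huber's comparison of nearby cycles \cite[3.5.13]{Hu} for a constant family. Both hold equally over $F$ for varieties over $\kappa$.

\begin{lemma}\label{sharp}
\begin{enumerate}
\item The functor $Z\mapsto Z^\sharp$ preserves fiber products and torsors under smooth groups. It takes a closed subvariety and its complement to an \emph{open} subsheaf and its closed complement. In particular $Z^\sharp$ has open diagonal, and local systems on $Z$ define local systems on $Z^\sharp$.
\item The functor $R\Gamma_c(Z^\sharp,-)$ is defined. If $Z$ is smooth of dimension $n$ and $\cL$ is a local system, then $R\Gamma_c(Z^\sharp,\cL)=R\Gamma(Z,\cL)[2n]$.
\item If moreover $j:Z\to Z'$ is an immersion, then $\red_!(j_*\cL)$ is the extension by zero of $\cL[-2n]$ from $Z^\sharp$ to $Z'^\sharp$.
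\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that $R^\circ$ is a product of rings $\mO_F$. Then \'etale covers of $R^\circ/R^{\circ\circ}$ split. The vanishing of finitely many $f_i\in R^\circ$ modulo $R^{\circ\circ}$ is the open condition that $|f_i|<1$ at rank one points.

(ii) For smooth $Z$, the map $\red$ is surjective by Hensel's lemma. It is cohomologically smooth, with open $n$-balls as fibers. So $\red_!\Lambda=\Lambda[-2n]$, and the formula follows from \eqref{comp}. For any $Z\subset\mathbb P^N$, the preimage of $Z^\sharp$ in $\mathbb P^{N,\dagger}$ is a smooth atlas.

(iii) Over $Z^\sharp$ this follows from the proof of (ii). By \eqref{comp} and excision, the stalk at a point $z\in Z'(\kappa)$ outside $Z$ is $R\Gamma_z(Z'_\kappa,j_*\cL)=0$.
\end{proof}

For an ind-variety we define $Z^\sharp$ as the increasing union of the corresponding open subsheaves. Put $A=W(R^\circ)$ and $\fka=\bigcup_t[t]A$, where $t$ runs through the pseudo-uniformizers. The sign $\equiv$ means congruence modulo $\fka$. The pair $(A,\fka)$ is henselian. The ring $A/\fka$ is $\varpi$-torsion free, with $\varpi$-adic completion $W(R^\circ/R^{\circ\circ})$.

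Put $LG^\sharp(R)=G((A/\fka)[1/\varpi])$. Let $Q=L^+\mathcal Q$ be a parahoric subgroup of $LG$, a congruence subgroup of one, or one of the groups $J_y$ below. The model $\mathcal Q$ is smooth \cite{Yu2}, and $LG/Q$ is an ind-variety by \cite{BS}. Put
\[Q^\dagger(R)=\mathcal Q(A),\qquad Q^\sharp(R)=\mathcal Q(A/\fka),\qquad\wh Q=\ker(Q^\dagger\to Q^\sharp).\]
By smoothness, $Q^\dagger\to Q^\sharp$ is surjective, and $\wh Q\cong\fka^{\dim G}$ as a sheaf of sets. Beauville--Laszlo gluing and the splitting of \'etale covers give $LG^\sharp/Q^\sharp=(LG/Q)^\sharp$.

\subsection{Shtukas and their reduction}

Let $\mathscr A$ be the apartment of $T$ in the extended building of $G_{\breve K}$. Fix a $\sigma$-fixed point $o\in\mathscr A$. Let $\cG$ be the parahoric model at $o$, and put $P=L^+\cG$. Fix a regular cocharacter $\lambda$ of $T$. It defines the positive roots, their sum $2\rho$, and opposite unipotent groups $U$ and $U^-$.

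Let $\eta=\Spd\breve K$. An $R$-point of $\eta$ gives an ideal $(\xi)\subset A$, and we choose $\xi\equiv\varpi$. Let $L_\xi^+G\subset L_\xi G$ be the loop groups at $\xi$, and put $\Gr=L_\xi^+G\backslash L_\xi G$. The Satake sheaf $\cS_V$ on $\Gr$ is $L_\xi^+G$-equivariant and universally locally acyclic (ULA) over $\eta$ \cite[Ch.~VI]{FS}. We normalize it by
\begin{equation}\label{satake}
R\Gamma_c(L^+_\xi G\backslash L_\xi^+G\,\xi^\nu L_\xi U^-,\ \cS_V)=V(\nu)[-\langle2\rho,\nu\rangle].
\end{equation}
Spaces over $\eta$ are tacitly restricted to the support of $\cS_V$.

The space $\cM_b\to\eta$ classifies $\cG$-torsors on $\{[t]\ne0\}\subset\Spa A$ with a Frobenius structure meromorphic along $\xi$, together with a framing $\iota$ by $b\sigma$ near $[t]=0$. It has an \'etale period map to $\Gr$ \cite[Lecture 23]{SW}, along which we pull back $\cS_V$. Over $\eta$ define
\[\wt\cN(R)=\cG(A[1/\xi]),\qquad\wt\cM=\{(g,h)\in\wt\cN\times LG^\sharp: g\equiv h^{-1}b\sigma(h)\}.\]
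An element $\beta\in P^\dagger$ acts on $\wt\cM$ by $(g,h)\mapsto(\beta^{-1}g\sigma(\beta),h\beta)$. The following is essentially contained in \cite{Gl}.

\begin{proposition}\label{present}
We have $\Gr=P^\dagger\backslash\wt\cN$ and $\cM_b=\wt\cM/P^\dagger$. On $\wt\cM$, the period map and the map $g\mapsto L_\xi^+G\,g$ differ by the right action of $L_\xi^+G$.
\end{proposition}

\begin{proof}
We may assume that $R^\circ$ is a product of rings $\mO_F$. Then every $\cG$-torsor on the analytic locus of $\Spa A$ is trivial, and the ring of functions on this locus is $A$ \cite{An,Ke}. Modifying the trivial torsor along $\xi$ gives the first equality.

A framed shtuka extends over $[t]=0$ by means of its framing. Trivialize the extension. We get $g\in\wt\cN(R)$ and $\iota\in G(B)$ with $\iota g=b\sigma(\iota)$, where $B=\varinjlim_rA\langle[t]/\varpi^r\rangle[1/\varpi]$. The pair $(g,\iota)$ is unique up to $P^\dagger$. Let $h\in LG^\sharp(R)$ be the reduction of $\iota$.

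Conversely, given $(g,h)$, lift $h$ to $\iota_0\in G(B)$ and put $\iota_{n+1}=b\sigma(\iota_n)g^{-1}$. Then $\iota_n^{-1}\iota_{n+1}=g\sigma(\iota_{n-1}^{-1}\iota_n)g^{-1}$. So, in a faithful representation, $\iota_n^{-1}\iota_{n+1}-1$ has entries in $[t]^{q^n}\varpi^{-c(n+1)}A\langle[t]/\varpi^r\rangle$ for suitable $t,c,r$. Hence the $\iota_n$ converge to a framing that reduces to $h$. The same estimate shows that this framing is unique.

Finally, $\sigma(\iota)$ is regular along $\xi$, and the period is the class of $g\cdot(b\sigma(\iota))^{-1}$.
\end{proof}

The coordinate $h$ defines $\red:\cM_b\to(LG/P)^\sharp$. The tube $]z[$ is the open subspace $\red^{-1}(z)$.

\subsection{A comparison lemma}

Call a map \emph{acyclic} if, v-locally on the target $Y$, it is a projection $\fka^n\times Y\to Y$. Over a perfectoid base, $\fka$ is the increasing union of the $[t^{1/p^i}]A$, and each of these is a countable product of closed discs. A closed disc has trivial cohomology, and cohomology commutes with such limits \cite[14.9]{Sc}. So pullback along an acyclic map is fully faithful. It follows by descent that, on a space with an action of $Q^\sharp$, equivariance for $Q^\sharp$ and equivariance for $Q^\dagger$ are the same.

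\begin{lemma}\label{compare}
For $i=1,2$ let $f_i:Y_i\to Y$ be compactifiable, representable in locally spatial diamonds and of finite dimension. Let $\cK_i$ be ULA over $Y$, with relative dual $\bD\cK_i$. Let $q_i:\wt Y\to Y_i$ be acyclic maps over $Y$. Then an isomorphism $q_1^*\bD\cK_1\cong q_2^*\bD\cK_2$ induces an isomorphism $f_{1!}\cK_1\cong f_{2!}\cK_2$.
\end{lemma}

\begin{proof}
For every complex $\cB$ on $Y$, the ULA property \cite[IV.2.19]{FS} and acyclicity give
\[\RHom(f_{i!}\cK_i,\cB)=R\Gamma(Y_i,\bD\cK_i\otimes f_i^*\cB)=R\Gamma(\wt Y,q_i^*\bD\cK_i\otimes\cB|_{\wt Y}).\]
Now apply Yoneda's lemma.
\end{proof}

\section{Deligne--Lusztig varieties of arbitrary depth}

\subsection{The groups $J_y$}

\begin{definition}\label{howe}
A \emph{Howe factorization} of $\theta$ consists of twisted Levi subgroups $T\subset G^0\subset\dots\subset G^s=G$, integers $0<r_0<\dots<r_{s-1}$, and an equality $\theta=\theta_{-1}\theta_0\cdots\theta_s$. Here $\theta_{-1}$ has depth zero. For $i\ge0$, the character $\theta_i$ comes from a character of $p$-power order of the torus $G^i_{\rm ab}=G^i/G^i_{\rm der}$. For $0\le i<s$, that character is $G^{i+1}$-generic of depth $r_i$ in the sense of \cite[\S\S8--9]{Yu}.
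\end{definition}

For existence, see \cite[\S3.6]{Ka} and \cite[Lemma 8.1]{Yu}. Put $r_\alpha=r_i$ if $\alpha$ is a root of $G^{i+1}$ but not of $G^i$, and $r_\alpha=0$ if $\alpha$ is a root of $G^0$. Singular roots have $r_\alpha=0$.

Choose Chevalley coordinates $u_\alpha$ over $\breve K$. Regard $\alpha$ as the affine function on $\mathscr A$ for which $u_\alpha(\varpi^n)\in G_{y,e}$ exactly when $\alpha(y)+n\ge e$. Then $\varpi^\nu$ acts by $y\mapsto y-\nu$. Call $y$ \emph{general} if $2\alpha(y)\notin\Z$ for all $\alpha$. For general $y$ put
\[J_y=G^0_{y,0}\,G^1_{y,r_0/2}\cdots G^s_{y,r_{s-1}/2},\qquad J_y^+=J_y\cap G_{y,0+}.\]
This group is the product of $L^+T$ and the affine root groups with $\alpha(y)+n>r_\alpha/2$. It has an Iwahori decomposition for every system of positive roots. The \emph{walls} are the hyperplanes $\alpha(y)\in r_\alpha/2+\Z$. Let $d(y,y')$ be the number of walls between $y$ and $y'$. Then $J_yJ_{y'}/J_{y'}$ is an affine space of dimension $d(y,y')$.

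The Lang map $h\mapsto h^{-1}\sigma(h)$ and $\theta$ define a multiplicative local system $\cL$ on $L^+T$. We fix its sign so that $R_0=\theta$ when $G=T$. By \cite[\S4]{Yu}, for $i<s$ the map from $J_y\cap LG^i$ to $L^+G^i_{\rm ab}$ modulo depth $>r_i$ extends to a homomorphism on $J_y$ that kills the root groups. So $\cL$ extends to a multiplicative local system on $J_y$ which is trivial on the root groups. These extensions agree on $J_y\cap J_{y'}$. They therefore define a local system on $J_yJ_{y'}$, still written $\cL$.

Let $\wt W^0$ be the Iwahori--Weyl group of $(G^0,T)$, and $\wt W_\theta\subset\wt W^0$ the stabilizer of $\cL$. For $x\in\wt W^0$ choose a representative $\dot x$, with $\dot x=\varpi^\nu$ for translations. The \emph{cells} $C_x=J_y\dot xJ_{y'}$ are pairwise disjoint.

\begin{lemma}\label{intertwine}
Let $g\in LG(\kappa)$ lie in no cell. Then $\cL(u)\otimes\cL^{-1}(g^{-1}ug)$ is non-trivial on the identity component of $J_y^+\cap gJ_{y'}^+g^{-1}$.
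\end{lemma}

\begin{proof}
Suppose that it is trivial. By spreading out we may assume $\kappa=\ol k$. Over a suitable finite field, the trace function of this local system is then $1$ on the whole intersection. So, for some unramified $K'$, the element $g\in G(K')$ intertwines the characters of $J_y^+$ and $J_{y'}^+$ defined by $\theta\circ N_{K'/K}$. We claim that $g\in J_y^+G^0(K')J_{y'}^+$. By the Bruhat decomposition of $G^0$, this contradicts the hypothesis.

For $y=y'$ the claim is \cite[Proposition 4.1, Theorem 9.4]{Yu}. We check that the proof allows two points. After twisting, $\theta_s=1$. Put $G'=G^{s-1}$ and $r=r_{s-1}$. On Yu's group $H_y=(G',G)_{y,(r,r/2)}\subset J_y^+$, the character is given by a generic element $X^*$ of depth $-r$. Intertwining means that $X^*+\mathfrak h_y^\bullet$ meets $\Ad(g)(X^*+\mathfrak h_{y'}^\bullet)$, where $\bullet$ denotes the dual lattice. The intersection is open, so it contains a regular semisimple element.

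Apply \cite[Lemma 8.6]{Yu} at each of the two points. After multiplying $g$ by elements of $H_y$ and $H_{y'}$, we find that $g$ takes a regular semisimple element of $X^*+\mathfrak g'^*_{y',(-r)+}$ into $X^*+\mathfrak g'^*_{y,(-r)+}$. Move $y'$ slightly and make a tame extension, so that $y=ty'$ with $t\in T$. Since $t$ fixes $X^*$, \cite[Lemma 8.3]{Yu} gives $gt^{-1}\in G'$. Thus $g\in G'$, and we conclude by induction on $s$.
\end{proof}

\begin{lemma}\label{disc}
Let $y$ be general and close to $o$. Let $a\in P(F)$ lie outside $P(\mO_F)J_y(F)$. Then there is a map $u:D\to\wh P$ from the open unit disc over $F$ such that $a^{-1}ua$ takes values in $J_y$ and $R\Gamma_c(D,\cL(a^{-1}ua))=0$.
\end{lemma}

\begin{proof}
We may multiply $a$ by $P(\mO_F)$ on the left and by $J_y(F)$ on the right. As $P/G_{y,0}$ is proper, we may assume $a\in G_{y,0}$. The sets $G^{i+1}_{y,e}G^i_{y,0}J_y$ with $0<e\le r_i/2$ form a finite chain from $G_{y,0}$ down to $J_y$. Move $a$ as far down this chain as possible. Then $a=a_1l$, with $a_1\in G^{i+1}_{y,e}$, $l\in G^i_{y,0}$ and $0<e<r/2$, where $r=r_i$. Since we cannot go further, $a_1$ has a coordinate $c$ with $|c|>1$ along an affine root $\alpha+n$, where $\alpha(y)+n=e$ and $r_\alpha=r$.

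Put $u(v)=u_{-\alpha}([v]\varpi^{r-n})$ for $|v|<1$. It lies in $G^{i+1}_{y,r-e}$ and in $H=(G^i,G^{i+1})_{y,(r,r/2)}\subset J_y$. Its commutator with $a_1$ lies in $G^{i+1}_{y,r}\subset H$. Modulo depth $>r$, the torus component of this commutator is $\alpha^\vee(1\pm[cv]\varpi^r)$. The element $l$ normalizes $H$ and preserves $\cL|_H$.

The factors $\theta_j$ with $j<i$ are trivial on $H$. Those with $j>i$ are invariant under conjugation by $G^{i+1}$ and trivial on $u(v)$. So only $\theta_i$ contributes. By genericity, $\cL(a^{-1}ua)$ is a non-trivial Artin--Schreier sheaf for a covering $w^p-w=c'v$ with $|c'|>1$. This covering of $D$ is again an open disc, which gives the vanishing.
\end{proof}

\subsection{Convolution}

Let $\cH(y,y')$ be the derived category of complexes on $LG^\sharp$ with bounded support that are equivariant against $\cL$, for $J_y^\sharp$ on the left and $J_{y'}^\sharp$ on the right. Define $\cH_\eta(y,y')$ in the same way on $LG^\sharp\times\eta$. Convolution is given by
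\[(\cA*\cB)(g)=R\Gamma_c\bigl(h\in(LG/J_{y'})^\sharp,\ \cA(h)\otimes\cB(h^{-1}g)\bigr).\]
Let $\Delta_{y,y'}$ be the extension by zero of $\cL[-d(y,y')]$ from $(J_yJ_{y'})^\sharp$. The objects $\Delta_{y,y}$ are units. For $x\in\wt W_\theta$, let $\Delta^x_{y,y'}\in\cH(y,y')$ be the right translate of $\Delta_{y,xy'}$ by $\dot x$. It is supported on $C_x^\sharp$. We write $\Delta^\nu_{y,y'}$ when $\dot x=\varpi^\nu$.

\begin{lemma}\label{cells}
Every object $\cA$ of $\cH(y,y')$ or $\cH_\eta(y,y')$ has a finite filtration whose graded pieces are its restrictions to the $C_x^\sharp$, extended by zero. For $x\notin\wt W_\theta$ this piece is killed by a power of $\ell$. If $x\in\wt W_\theta$ and $\cA(\dot x)=M[-d(y,xy')]$ with $M$ finite free, the piece is $M\otimes\Delta^x_{y,y'}$.
\end{lemma}

\begin{proof}
Each geometric point is in the orbit of some $g\in LG(\kappa)$. On the stabilizer of $g$, equivariance identifies the constant complex $\cA(g)$ with its twist by $\cL(u)\otimes\cL^{-1}(g^{-1}ug)$. If $g$ lies in no cell, Lemma \ref{intertwine} gives a connected variety on which this twist has non-trivial monodromy of $p$-power order. Taking sections of the cohomology sheaves modulo $\ell$ gives $\cA(g)=0$. The filtration now comes from Lemma \ref{sharp}(i).

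If $x\notin\wt W_\theta$, the twist is a non-trivial Kummer sheaf on some $\Gm$ in the stabilizer of $\dot x$. Its cohomology is killed by a power of $\ell$, hence so is the piece. The last assertion holds because the stabilizer of $\dot x$ is connected.
\end{proof}

Call $\cA\in\cH(y,y')$ \emph{finite} if, after inverting $\ell$, it is a successive extension of shifts of the $\Delta^x_{y,y'}$. This holds if its stalks are perfect complexes, as one sees by filtering each piece by its cohomology sheaves. Write $\cA\sim\cB$ if two finite objects have the same class in the Grothendieck group of finite objects. Equivalently, their stalks at each $\dot x$ have the same Euler characteristic.

\begin{lemma}\label{conv}
Put $\mathcal C=\Delta_{y,y'}*\Delta_{y',y''}$.
\begin{enumerate}
\item If $d(y,y'')=d(y,y')+d(y',y'')$, then $\mathcal C\cong\Delta_{y,y''}$.
\item In general $\mathcal C$ is finite, and $\mathcal C\sim\Delta_{y,y''}$.
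\item Suppose that no wall of a singular root separates $y$ from $y'$, or that none separates $y'$ from $y''$. Then $\mathcal C\cong\Delta_{y,y''}$ after inverting $\ell$.
\item Over $\Lambda$, the object $\Delta_{y,y'}$ has an inverse for convolution, and this inverse is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Order the roots so that $\alpha(y)\ge\alpha(y'')$ for positive $\alpha$. The positive part of $J_{y'}$ lies between those of $J_{y''}$ and $J_y$, and the negative parts are nested in the opposite order. By the Iwahori decomposition, $J_yJ_{y'}J_{y''}=J_yJ_{y''}$ and $J_yJ_{y'}\cap J_{y''}J_{y'}=J_{y'}$. So the multiplication map is an isomorphism onto $J_yJ_{y''}$.

(ii) For $x\in\wt W_\theta$, the stalk at $\dot x$ is $R\Gamma_c(Z^\sharp,\cL')[-d(y,y')-d(y',y'')]$. Here $Z=(J_yJ_{y'}\cap\dot xJ_{y''}J_{y'})/J_{y'}$, and $\cL'$ is a rank one local system that is equivariant for the Teichm\"uller torus in $L^+T$. Stratify $Z$ by smooth invariant subvarieties and apply Lemma \ref{sharp}(ii). We see that $R\Gamma_c(Z^\sharp,\cL')$ is perfect, and has the Euler characteristic of the fixed locus. This locus is a point for $x=1$ and is empty otherwise. Finally, $d(y,y')+d(y',y'')$ and $d(y,y'')$ have the same parity.

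(iii) By (i), it is enough to treat the case where $y''=y$ and one wall separates $y$ from $y'$. Let $\alpha$ be its root, and take both points near a generic point $y_0$ of the wall. On $C_1$ the convolution is $\cL\otimes R\Gamma_c(\mathbb A^{1,\sharp},\Lambda)[-2]=\cL$.

If $r_\alpha>0$, then $J_yJ_{y'}J_y\subset L^+T\cdot G_{y_0,0+}$ meets no other cell. So $\mathcal C\cong\Delta_{y,y}$ over $\Lambda$.

If $r_\alpha=0$, the support lies in the group $Q=G^0_{y_0,0}J_y$, and $Q/J_y=\mathbb P^1$. The only other cell in $Q$ is that of the reflection in the wall. There $Z=\Gm$, and the Bruhat decomposition in $SL_2$ identifies $\cL'$ with $(\alpha^\vee)^*\cL^{\pm1}$. This Kummer sheaf has torsion cohomology if $\alpha$ is not singular.

(iv) By (i) and the proof of (iii), only a single wall with $r_\alpha=0$ remains. Work on $Q$ modulo a small congruence subgroup. For an equivariant constructible complex $\cF$ on $Q$, put $\cF^\sharp=\red_!\cF[2\dim J_y]$. Since $Q/J_y$ is proper, base change and the K\"unneth formula give $(\cF_1*\cF_2)^\sharp=\cF_1^\sharp*\cF_2^\sharp$. By Lemma \ref{sharp}(iii), $(j_*\cL[1])^\sharp=\Delta_{y,y'}$, where $j$ is the inclusion of the open cell.

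The wild part of $\cL$ extends to $Q$ and can be twisted away. So we are in the monodromic Hecke category of a reductive group of semisimple rank one. There $j_!\cL[1]$ is inverse to $j_*\cL[1]$ \cite[\S3]{LY}. That identity holds over $\Lambda$. It only uses that a Kummer sheaf, extended by $!$ at $0$ and by $*$ at $\infty$, has no cohomology on $\mathbb P^1$.
\end{proof}

\subsection{Affine Deligne--Lusztig varieties}

For $\cA$ in $\cH(y,\sigma y)$ or $\cH_\eta(y,\sigma y)$, put
\[\Tr_b(\cA)=R\Gamma_c\bigl(h\in(LG/J_y)^\sharp,\ \cA(h^{-1}b\sigma(h))\bigr).\]
The integrand descends to $LG/J_y$ because $\sigma^*\cL\cong\cL$. The group $G_b(K)$ acts by left translation. For $\cA\in\cH(y,y')$ and $\cB\in\cH(y',\sigma y)$ we have
\begin{equation}\label{cyclic}
\Tr_b(\cA*\cB)\cong\Tr_b(\cB*\sigma\cA).
\end{equation}
Indeed, the left side integrates $\cA(h^{-1}h')\otimes\cB(h'^{-1}b\sigma(h))$ over $(h,h')$. The substitution $h''=b\sigma(h)$, which is an isomorphism, turns it into the right side.

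\begin{lemma}\label{finite}
If $\cA$ is finite, then $\bigoplus_i\Ext^i(\Tr_b\cA,\pi)$ is finite-dimensional. Hence $\Ext^*(\Tr_b\cA,\pi)$ depends only on the class of $\cA$ modulo $\sim$.
\end{lemma}

\begin{proof}
We may take $\cA=\Delta^x_{y,\sigma y}$. A bounded affine Deligne--Lusztig variety is locally perfectly of finite type, and has finitely many $G_b(K)$-orbits of irreducible components \cite{HV}. So the support of the integrand has a finite stratification by pieces $G_b(K)\times^{\mathsf U}Z$, with $\mathsf U$ compact open and $Z$ a smooth variety. Such a piece contributes a shift of $\cInd_{\mathsf U}^{G_b(K)}R\Gamma(Z,\cL)$. Now use that $\pi$ is admissible.
\end{proof}

Let $\nu\in X_*(T)$, and put $\tau=\Ad(b_\nu)\sigma$. Let $\bar\nu$ be the average of the $\sigma$-orbit of $\nu$, and $M$ its centralizer. Then $\bar\nu$ is the Newton point of $b_\nu$, and $G_{b_\nu}(K)=M(\breve K)^\tau$. There is a unique point $o_\nu\in o+(1-\sigma)X_*(T)_\R$ with $\tau o_\nu=o_\nu-\bar\nu$. The vector $o_\nu-o$ lies in the span of the $\sigma^i\nu$. Put $y_\nu=o_\nu+\epsilon\lambda$ with $\epsilon>0$ small.

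\begin{definition}\label{defDL}
Put $P_\nu=M_{o_\nu,0}$, $\mathsf P_\nu=P_\nu^\tau$ and $J^M=J_{y_\nu}\cap LM$. Define
\[DL_\nu=\{h\in P_\nu/J^M: h^{-1}\tau(h)\in J^M\tau(J^M)\},\]
with the local system $\cL(h^{-1}\tau(h))$.
\end{definition}

This variety is smooth because the Lang map is \'etale. It is the variety $DL_0$ of the triple $(G_{b_\nu},T,\theta)$.

\begin{proposition}\label{straight}
We have $\Tr_b(\Delta^\nu_{y_\nu,\sigma y_\nu})\cong\Pi_{b,\nu}$.
\end{proposition}

\begin{proof}
We follow the Hodge--Newton argument of \cite{GHKR}. Write $J=J_{y_\nu}$. Let $N$ and $\bar N$ be the unipotent groups whose roots are positive and negative on $\bar\nu$. Then $J=J^NJ^MJ^{\bar N}$, with $\tau J^N\subset J^N$ and $\tau J^{\bar N}\supset J^{\bar N}$. So every $g\in J\tau(J)$ has the form
\[g=n\,l\,\tau(\bar n),\qquad n\in J^N,\quad l\in J^M\tau(J^M),\quad\bar n\in J^{\bar N}.\]
We show that $g$ is $\tau$-conjugate under $J$ to an element of $J^M\tau(J^M)$. Measure depth at $o_\nu$. Conjugation by $l$ preserves depth, while $\tau$ on $N$ and $\tau^{-1}$ on $\bar N$ increase it by at least a fixed positive amount.

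The element $g$ is conjugate to $\bar nnl$. Write $n^{-1}\bar nn=n_1l_1\bar n_1$, with all three factors at least as deep as $\bar n$. Then
\[\bar nnl=(nn_1)(l_1l)\tau(\bar n'),\qquad\bar n'=\tau^{-1}(l^{-1}\bar n_1l)\in J^{\bar N},\]
and $\bar n'$ is deeper than $\bar n$. In the limit we reach $\bar n=1$. Next, $nl$ is conjugate to $(l\tau(n)l^{-1})l$, and $l\tau(n)l^{-1}\in J^N$ is deeper than $n$. In the limit we reach $n=1$.

By Lang's theorem in $P_\nu$, the resulting element is $h_1^{-1}\tau(h_1)$ with $h_1\in P_\nu$. So the integrand vanishes unless $b$ is $\sigma$-conjugate to $b_\nu$. For $b=b_\nu$, its support is $G_b(K)\cdot DL_\nu$. The translates of $DL_\nu$ indexed by $G_b(K)/\mathsf P_\nu$ lie over disjoint closed subvarieties of $LG/G_{y_\nu,0}$, and a bounded set meets only finitely many of them. So the support is $G_b(K)\times^{\mathsf P_\nu}DL_\nu$.

A power $\tau^i$ acts on $\mathscr A$ as translation by $-i\bar\nu$. Hence $\dim J^N/\tau J^N=d_b$, and $d(y_\nu,\tau y_\nu)=\dim DL_\nu+d_b$. Lemma \ref{sharp}(ii) finishes the proof.
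\end{proof}

\section{The level $\fkp^m$ space and its local model}

From now on $y=o+\epsilon\lambda$ and $J=J_y$. Let $P_m\subset P$ be the congruence subgroup of level $\fkp^m$, and put $\ol P=P/P_m$. We choose $m$ so that $P_m\subset J$ and $\cL$ descends to $\ol J=J/P_m$. In general, a bar denotes the image in $\ol P$ of the intersection with $P$. Since $\xi$ is invertible in $W(R)/\varpi^m$, reduction modulo $\varpi^m$ is a map $\wt\cN\to\ol P^\Diamond$.

\subsection{Level structures without reduction}

Let $\cF$ be a constructible complex on $\ol P$ that is equivariant against $\cL$ for $J\times\sigma(J)$. Put $\cF^\vee=\mathcal{H}om(\cF,\Lambda)$. Let $\cF'$ be the complex $\cF(a^{-1}\sigma(a))$ on $P/J$. With coordinates $(g,h,a)$, define
\[\cM^J=(\wt\cM\times(P/J)^\Diamond)/P^\dagger,\qquad\cK=\cS_V\otimes\cF(a^{-1}g\sigma(a)).\]
The covering $\cM_{b,m}$ classifies the $a_0\in\ol P^\Diamond$ with $g=a_0\sigma(a_0)^{-1}$ modulo $\varpi^m$. Over it, the substitution $a\mapsto a_0a$ turns $\cM^J$ into a product and $\cK$ into $\cS_V\boxtimes\cF'$. Hence $\cK$ is ULA over $\eta$ \cite[IV.2]{FS}, and
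\begin{gather}
\bD\cK=\bD\cS_V\otimes\cF^\vee(a^{-1}g\sigma(a))[2\dim P/J],\label{dual}\\
R\Gamma_c(\cM^J,\cK)=R\Gamma_c\bigl(\cM_b,\cS_V\otimes R\Gamma_c(P/J,\cF')\bigr).\label{push}
\end{gather}
In positive depth, $P/J$ is in general not proper. A reduction map to $(LG/J)^\sharp$ then exists only on the closed subspace
\[\cM^\circ=(\wt\cM\times(P/J)^\dagger)/P^\dagger=\wt\cM/J^\dagger.\]

\begin{proposition}\label{boundary}
\begin{enumerate}
\item The $!$-pushforward of $\cK$ from $\cM^J\setminus\cM^\circ$ to $(LG/P)^\sharp\times\eta$ is zero.
\item $R\Gamma_c(P/J,\cF')\cong R\Gamma(P/J,\cF')$, equivariantly for $\cG(\mO)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Fix a geometric point, represented by $h\in LG^\sharp(F)$. Let $\mathcal T\subset\wt\cN_F$ be defined by $g\equiv h^{-1}b\sigma(h)$, and put $O=(P/J)^\Diamond\setminus(P/J)^\dagger$. The fiber is $Y_1=(\mathcal T\times O)/\wh P$. Put $Y_2=(\wh P_m\backslash\mathcal T)\times O$, where $\wh P_m$ acts by left multiplication.

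By Proposition \ref{present}, $Y_2$ is open in $(\Gr\times\ol P^\Diamond\times(P/J)^\Diamond)_F$. The formula for $\cK$ defines a ULA complex on $Y_2$, whose dual is given by \eqref{dual} up to a shift. Lemma \ref{compare}, with $\wt Y=\mathcal T\times O$, shows that $R\Gamma_c(Y_1,\cK)$ is a shift of $R\Gamma_c(Y_2,\cK)$.

Let $\mathcal C$ be the compactly supported cohomology of the fiber of $Y_2$ over a geometric point $a$ of $O$. Take $u:D\to\wh P$ from Lemma \ref{disc}. Left multiplication of $g$ by $u$ preserves this fiber and $\cS_V$, and it twists $\cK$ by $\cL(a^{-1}ua)$. So $\mathcal C\otimes\cL(a^{-1}ua)\cong\mathcal C\otimes\Lambda$ on $D$. Applying $R\Gamma_c(D,-)$ gives $0=\mathcal C[-2]$.

(ii) Take $b=1$ and $V$ trivial. Then $\cM_b=G(K)/\cG(\mO)$, and the assertion follows from (i) and \eqref{comp}.
\end{proof}

\subsection{The sheaf of vanishing cycles}

Now take $\cF=j_*\cL[d(y,\sigma y)]$, where $j$ is the inclusion of $J\sigma(J)/P_m$ in $\ol P$. The Lang map is \'etale, so $\cF'$ is the $*$-extension of $\cL[\dim DL_0]$ from $DL_0$. By Proposition \ref{boundary} and \eqref{push},
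\begin{equation}\label{integral}
H_b(V)=R\Gamma_c(\cM^\circ,\cK).
\end{equation}

The local model is $\cN=\Gr\times\ol P^\Diamond$. By Proposition \ref{present}, $\cN^\circ=P_m^\dagger\backslash\wt\cN$ is a $\ol P^\dagger$-torsor over $\Gr$, and it is closed in $\cN$. It has a reduction map
\[\red:\cN^\circ\longrightarrow(P_m\backslash LG)^\sharp\times\eta.\]
The fibers of $\red$ are open in $\cN^\circ$ by Lemma \ref{sharp}(i). They are stable under $\wh P$, so they are also open in $\cN$. In the same way, the fibers of $\cM^\circ\to(LG/J)^\sharp\times\eta$ are open in $\cM^J$.

\begin{definition}
Let $\Psi_V$ be the pullback to $LG^\sharp\times\eta$ of $\red_!(\cS_V\boxtimes\cF)[2\dim\ol J]$.
\end{definition}

The construction is equivariant for $J^\dagger\times\sigma(J)^\dagger$. So $\Psi_V$ is an object of $\cH_\eta(y,\sigma y)$, by Section 2.3. For the trivial representation, Lemma \ref{sharp}(iii) gives
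\begin{equation}\label{unit}
\Psi_{\mathbf 1}=\Delta_{y,\sigma y}.
\end{equation}

\begin{proposition}\label{trace}
The $!$-pushforward of $\cK$ from $\cM^\circ$ to $(LG/J)^\sharp\times\eta$ is $\Psi_V(h^{-1}b\sigma(h))$, equivariantly for $G_b(K)$. Hence $H_b(V)\cong\Tr_b(\Psi_V)$.
\end{proposition}

\begin{proof}
Pull back to $Y=LG^\sharp\times\eta$, with coordinate $h$. By base change, the two complexes are the $!$-pushforwards of
\[\cK\ \text{ on }Y_1=\wt\cM/\wh J,\qquad\cS_V\boxtimes\cF[2\dim\ol J]\ \text{ on }Y_2=\wh P_m\backslash\wt\cM.\]
Here $\wh J$ acts by $\sigma$-conjugation on $g$, and $\wh P_m$ by left multiplication. The spaces $Y_1$ and $Y_2$ are open in $\cM^J\times_\eta Y$ and $\cN\times_\eta Y$, so both complexes are ULA over $Y$.

Both duals pull back to $\bD\cS_V\otimes\cF^\vee(g)[2\dim P/J]$ on $\wt\cM$. For $Y_1$ this uses \eqref{dual} and the last assertion of Proposition \ref{present}. All these data are equivariant for $G_b(K)\times J^\dagger$. We apply Lemma \ref{compare} to the quotient stacks by this group. By Section 2.3, the resulting isomorphism descends from the quotient by $J^\dagger$ to the quotient by $J^\sharp$. Now use \eqref{integral}.
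\end{proof}

\section{Vanishing cycles}

\subsection{Constant terms}

For $\dot x$ in the normalizer of $T(\breve K)$, put $S_{\dot x}=P_m\backslash P_m\,LU\,\dot x$ and
\[\CT_{\dot x}(V)=R\Gamma_c(S_{\dot x}^\sharp,\Psi_V).\]
Let $U'$ and $U'^-$ be the conjugates of $U$ and $U^-$ by $\dot x^{-1}$. Let $\Gr^-_\nu\subset\Gr$ be the orbit of $\xi^\nu$ under $L_\xi U'^-$.

\begin{proposition}\label{CT}
We have $\CT_{\dot x}(V)=0$ unless $\dot x=\dot w\varpi^\nu$ with $\dot w\in P$. In that case there is an $I_K$-equivariant isomorphism
\[\CT_{\dot x}(V)\cong R\Gamma_c(\Gr^-_\nu,\cS_V)\otimes\chi_\nu\otimes\CT_{\dot w}(\mathbf 1).\]
\end{proposition}

\begin{proof}
Put $\Omega=\red^{-1}(S_{\dot x}^\sharp)$ and $\cK'=\cS_V\boxtimes\cF[2\dim\ol J]$. Then $\Omega$ is locally closed in $\cN$, and $\CT_{\dot x}(V)=R\Gamma_c(\Omega,\cK')$. Put $\lambda'=\dot x^{-1}\lambda\dot x$, and let $t\in\Gm^\Diamond$ act on $\cN$ by
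\[z\longmapsto tz=\lambda([t])\,z\,\lambda'([t])^{-1}.\]
Replacing $\lambda$ by a multiple, we may assume that $\cK'$ is equivariant. The subspace $\Omega$ is stable under $\{|t|=1\}$. So for a geometric point $z$, the condition $tz\in\Omega$ has the form $|t|\in I_z$, for a locally closed subset $I_z\subset\R_{>0}$.

If $g\in\wt\cN(F)$ represents the $\Gr$-component of $z$, we write $z=\gamma g$ with $\gamma\in\ol P(F)$. Then $z\in\cN^\circ$ exactly when $\gamma$ is integral, and in that case $\red z$ is the product of the reductions of $\gamma$ and $g$.

\smallskip
\emph{Step 1: if $r\in I_z$, then $(r-\delta,r]\subset I_z$ for some $\delta>0$.}
We prove slightly more. Let $g\equiv\dot x_1u'$, where $\dot x_1$ normalizes $T$ and $u'\in LU'(\kappa)$. Put
\[g_t=(\dot x_1\lambda'\dot x_1^{-1})([t])\,g\,\lambda'([t])^{-1}.\]
Choose finitely many generators $f$ of the coordinate ring of $\cG$ over $\mO_{\breve K}$ that are homogeneous for this action, so that $f(g_t)=[t]^if(g)$. We have $f(g)\equiv0$ if $i<0$, and $f(g)\equiv f(\dot x_1)$ if $i=0$. Therefore
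\begin{equation}\label{contract}
g_t\in\wt\cN\quad\text{and}\quad g_t\equiv\dot x_1\qquad\text{for $|t|<1$ close to $1$.}
\end{equation}
A point of $\Omega$ has such a representative with $\dot x_1=\dot x$. This proves Step 1.

\smallskip
\emph{Step 2: if $(r-\delta,r)\subset I_z$, then $r\in I_z$.}
We may assume $r=1$. By the Iwasawa decomposition, $z=\gamma g$ with $g\equiv\dot x_1u'$ as above. By \eqref{contract}, the image of $tz$ in $P\backslash LG$ is $P\dot x_1$ for $|t|<1$ close to $1$. This image lies in $P\dot x\,LU'$, so $P\dot x_1=P\dot x$. We may therefore take $\dot x_1=\dot x$.

Then $tz=\gamma_tg_t$ with $\gamma_t=\Ad(\lambda[t])\gamma$. For $|t|<1$ close to $1$, the element $\gamma_t$ is integral with reduction in $\ol{LU}$. Let $f$ be a function on $\ol P$ of weight $i$. Then $|t|^i|f(\gamma)|\le1$. So $|f(\gamma)|\le1$, with strict inequality if $i<0$. If $i=0$, then $f(\gamma)$ reduces to $f(1)$. Thus $\gamma$ is integral, and $\lambda$ contracts its reduction to $1$. That reduction therefore lies in $\ol{LU}$, and $z\in\Omega$.

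\smallskip
\emph{Step 3: the points for which $I_z$ contains a neighborhood of $\infty$.}
Let the $\Gr$-component of $z$ lie in $\Gr^-_\nu$. After applying a large $t$, we can write $z=\gamma g$, where $g$ is $\xi^\nu$ times an element of $U'^-$ with coordinates in $\fka[1/\xi]$. For $|t|\ge1$ we then have
\[tz=\bigl(\lambda([t])\gamma\lambda'([t])^{-1}\bigr)\cdot\Ad(\lambda'[t])g,\qquad\Ad(\lambda'[t])g\equiv\varpi^\nu.\]
If this lies in $\Omega$, then $\dot x=\dot w\varpi^\nu$ with $\dot w\in P$, as in Step 2. In that case it lies in $\Omega$ exactly when $\Ad(\lambda[t])(\gamma\dot w^{-1})$ is integral with reduction in $\ol{LU}$. By the weight argument of Step 2, this holds for all large $|t|$ exactly when $\gamma\in\mathsf B\dot w$. Here $\mathsf B\subset\ol P^\Diamond$ is the product of $\ol{LU^-}{}^\Diamond$ and the image of $\wh{L^+T}$.

So the points in question form the invariant locally closed subspace
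\[\cN^-=\Gr^-_\nu\times\mathsf B\,\dot w\,\xi^\nu\]
if $\dot x=\dot w\varpi^\nu$, and there are none otherwise.

\smallskip
\emph{Step 4: a vanishing criterion.}
Let $\Omega'\subset\cN$ be locally closed and partially proper. Suppose that, for every $z$, the space $\{t:tz\in\Omega'\}$ is a topological disjoint union of annuli $\{r<|t|\le r'\}$ with $0\le r<r'<\infty$. We claim that $R\Gamma_c(\Omega',\cK')=0$.

Such an annulus is the complement of one closed disc in another, so its compactly supported cohomology vanishes. Hence ${\rm act}_!\Lambda=0$ for the action map ${\rm act}:\Gm^\Diamond\times\Omega'\to\cN$. By equivariance and the projection formula,
\[R\Gamma_c(\Gm,\Lambda)\otimes R\Gamma_c(\Omega',\cK')=R\Gamma_c(\cN,{\rm act}_!\Lambda\otimes\cK')=0.\]
This proves the claim.

\smallskip
\emph{Step 5: conclusion.}
By Steps 1 and 2, the components of $I_z$ have the form $(r,r']$ or $(r,\infty)$. They are open in $I_z$, because $I_z$ is locally closed. The second form occurs only for $z\in\cN^-$. The complement of $\cN^-$ is the union of two invariant locally closed pieces, and Step 4 applies to their intersections with $\Omega$. Hence $R\Gamma_c(\Omega,\cK')\cong R\Gamma_c(\Omega\cap\cN^-,\cK')$. This proves the first assertion.

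On $\cN^-$ the action extends to $t=\infty$, and the limit points lie in the open subspace $\red^{-1}(\dot x)$. Let $\Omega''$ consist of the $z\in\cN^-$ with $\red(tz)=\dot x$ for all $1\le|t|\le\infty$. It is open in $\cN^-$, because this range of $t$ is proper. Each orbit in $\cN^-$ meets it in a set $\{|t|>r\}$. So Step 4 applies to the complements of $\Omega''$ in $\Omega\cap\cN^-$ and in $\cN^-$. We obtain
\[\CT_{\dot x}(V)\cong R\Gamma_c(\cN^-,\cK')=R\Gamma_c(\Gr^-_\nu,\cS_V)\otimes\cL(\xi^\nu)\otimes R\Gamma_c(\mathsf B\dot w,\cF)[2\dim\ol J].\]
All these subspaces are defined over $\eta$, so the isomorphism respects $I_K$. The case $V=\mathbf 1$ identifies the last factor with $\CT_{\dot w}(\mathbf 1)$. Finally, the solutions of $\sigma^{[K':K]}(a)=\xi a$ form the Lubin--Tate torsor of $K'$ (cf.\ \cite[II.2]{FS}). Taking norms gives $\cL(\xi^\nu)=\chi_\nu$.
\end{proof}

\subsection{The filtration}

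Put $y^+=y+n\lambda$ for a large integer $n$. The walls between $y$ and $\sigma y$ pass through $o$, so they do not separate $y^+$ from $y$. By Lemma \ref{conv}(i),
\begin{equation}\label{additive}
\Delta_{y^+,y}*\Delta_{y,\sigma y}=\Delta_{y^+,\sigma y}.
\end{equation}

\begin{definition}
Put $\cW_\nu=\Delta_{y^+,y}^{-1}*\Delta^\nu_{y^+,\sigma y}\in\cH(y,\sigma y)$.
\end{definition}

By Lemma \ref{conv}(i), this does not depend on the large integer $n$.

\begin{proposition}\label{filt}
The object $\Psi_V$ has a finite filtration with graded pieces $V(\nu)\otimes\cW_\nu\otimes\chi_\nu$, one for each weight $\nu$ of $V$.
\end{proposition}

\begin{proof}
We have $J_{y^+}J/J=(J_{y^+}\cap LU)/(J\cap LU)$, and $\cL$ is trivial on $J_{y^+}\cap LU$. As $n$ grows, these groups exhaust $LU$. Only finitely many of the sets $LU\dot x$, with $x\in\wt W^0$, meet the bounded support of $\Psi_V$ or of $\Psi_{\mathbf 1}$. So for large $n$, the stalk of $\Delta_{y^+,y}*\Psi_V$ at every $\dot x$ is a shift of $\CT_{\dot x}(V)$. The shift does not depend on $x$, and it is the same for $V$ and for $\mathbf 1$.

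For $V=\mathbf 1$ we know these stalks from \eqref{unit} and \eqref{additive}. They are $\Lambda[-d(y^+,\sigma y)]$ at $1$, and zero at the other $\dot x$. By Proposition \ref{CT} and \eqref{satake}, the stalk of $\Delta_{y^+,y}*\Psi_V$ at $\dot x$ therefore vanishes unless $\dot x=\varpi^\nu$. There it is
\[V(\nu)\otimes\chi_\nu\,[-d(y^+,\sigma y)-\langle2\rho,\nu\rangle]=V(\nu)\otimes\chi_\nu\,[-d(y^+,\sigma y-\nu)].\]
By Lemma \ref{cells}, $\Delta_{y^+,y}*\Psi_V$ has a filtration with graded pieces $V(\nu)\otimes\Delta^\nu_{y^+,\sigma y}\otimes\chi_\nu$. Convolve with $\Delta_{y^+,y}^{-1}$.
\end{proof}

\subsection{Computing the cohomology}

We need one more fact about the varieties $DL_\nu$. In depth zero it goes back to \cite[\S9]{DL}, and related results in positive depth are in \cite{Ni,Ta3}.

\begin{proposition}\label{middle}
If no root is singular, then $R_\nu\otimes E$ is concentrated in degree $0$.
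\end{proposition}

\begin{proof}
Replacing $G$ by $G_{b_\nu}$, we may assume $\nu=0$. We invert $\ell$ throughout.

Put $y^-=o-\epsilon\lambda$. By Lemma \ref{conv}(iii), $\Delta_{y,\sigma y}=\Delta_{y,y^-}*\Delta_{y^-,\sigma y}$. Evaluate at $h^{-1}\sigma(h)$ and integrate over $(P/J)^\sharp$. This gives $R_0=R\Gamma(Z,\cL)[\dim Z]$ for the smooth variety
\[Z=\{h\in P/(J\cap J_{y^-}): h^{-1}\sigma(h)\in J_{y^-}\sigma(J)\}.\]
The variety $P/(L^+T\cdot G_{o,0+})$ is the quotient of a reductive group by a torus, so it is affine. The variety $P/(J\cap J_{y^-})$ is a bundle over it whose fiber is a homogeneous space of a unipotent group, so it is affine too. The immersion of $Z$ is affine, because $J_{y^-}\sigma(J)/P_m$ is affine. By Artin's vanishing theorem, $R_0$ lies in degrees $\le0$.

The same holds for $\theta^{-1}$. By Poincar\'e duality, it remains to prove $R\Gamma_c(DL_0,\cL)\cong R\Gamma(DL_0,\cL)$. By Proposition \ref{boundary}(ii), it suffices to prove $j_!\cL=j_*\cL$ on $\ol P$.

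The proofs of Lemma \ref{cells} and Lemma \ref{conv}(i),(iii) apply unchanged to ordinary constructible sheaves on $LG$, with $!$-convolution and with the $!$-extensions $\delta^x_{y,y'}$ of $\cL[d(y,xy')]$ from the cells. So $\delta_{\sigma y,y}$ is invertible. For $x\ne1$, convolving with it gives
\[\RHom(\delta^x_{y,\sigma y},\delta_{y,\sigma y})=\RHom(\delta^x_{\sigma y,\sigma y},\delta_{\sigma y,\sigma y})=0,\]
because the unit cell is closed. Hence the Verdier dual of $j_!\cL$ vanishes on all cells $C_x$ with $x\ne1$. By Lemma \ref{cells} it also vanishes outside the cells. So $j_!\cL=j_*\cL$.
\end{proof}

\begin{theorem}\label{final}
\begin{enumerate}
\item Over $\Lambda$, the complex $H_b(V)$ has a finite $G_b(K)\times I_K$-equivariant filtration with graded pieces $V(\nu)\otimes\Tr_b(\cW_\nu)\otimes\chi_\nu$.
\item For all $\nu$ and $\pi$, we have $\Ext^*(\Tr_b(\cW_\nu),\pi)=\Ext^*(\Pi_{b,\nu},\pi)$.
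\item If $\nu$ is orthogonal to all singular roots, then $\Tr_b(\cW_\nu)\cong\Pi_{b,\nu}$ after inverting $\ell$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) combines Propositions \ref{trace} and \ref{filt}.

By Lemma \ref{conv}(ii) and \eqref{additive}, we have
\begin{gather}
\cW_\nu\sim\Delta_{y^+,y}^{-1}*\Delta_{y^+,\sigma y}*\Delta^\nu_{\sigma y,\sigma y}=\Delta_{y,\sigma y}*\Delta^\nu_{\sigma y,\sigma y}\sim\Delta^\nu_{y,\sigma y},\label{rel1}\\
\Delta^\nu_{y,\sigma y}\sim\Delta_{y,y_\nu}*\Delta^\nu_{y_\nu,\sigma y},\qquad\Delta^\nu_{y_\nu,\sigma y}*\Delta_{\sigma y,\sigma y_\nu}\sim\Delta^\nu_{y_\nu,\sigma y_\nu}.\label{rel2}
\end{gather}
The two convolutions in \eqref{rel2} have isomorphic traces by \eqref{cyclic}. So (ii) follows from Lemma \ref{finite} and Proposition \ref{straight}.

Now let $\nu$ be orthogonal to the singular roots. These roots form a $\sigma$-stable set, so $y_\nu-y=o_\nu-o$ is orthogonal to them as well. Thus no wall of a singular root separates $\sigma y$ from $\sigma y-\nu$, or $y$ from $y_\nu$. By Lemma \ref{conv}(iii), each $\sim$ in \eqref{rel1} and \eqref{rel2} is an isomorphism after inverting $\ell$. This proves (iii).
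\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(iii)]
Restrict Propositions \ref{boundary} and \ref{trace} to the fiber over $z$. They show that $R\Gamma_c(\,]z[\,,\cS_V\otimes R_0)$ is the integral of $\Psi_V(h^{-1}b\sigma(h))$ over the cosets $hJ\subset z$. By Proposition \ref{filt} and \eqref{rel1}, we may replace $\Psi_V$ in the Grothendieck group by $\bigoplus_\nu V(\nu)\otimes\Delta^\nu_{y,\sigma y}\otimes\chi_\nu$.

The integral of $\Delta^\nu_{y,\sigma y}$ is $R\Gamma_c(Y_{z,\nu}^\sharp,\cL)[-d(y,\sigma y-\nu)]$. The shift has the parity of $\dim DL_0+\langle2\rho,\nu\rangle$. Stratify $Y_{z,\nu}$ by smooth ${\rm Stab}(z)$-stable subvarieties and apply Lemma \ref{sharp}(ii). On each stratum, $R\Gamma$ and $R\Gamma_c$ have the same class as virtual representations \cite{La}. The formula follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Part (i) follows from Theorem \ref{final}(i),(ii).

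For $\chi_\nu\ne\chi_{\nu'}$, the complex $R\Gamma(I_K,\chi_\nu^{-1}\chi_{\nu'})$ is killed by a power of $\ell$. So after inverting $\ell$, there are no extensions between graded pieces with different inertia characters, and the filtration splits according to these characters. Part (ii) now follows from Theorem \ref{final}(iii).

If no root is singular, then by Proposition \ref{middle} each $\Pi_{b,\nu}$ is, after inverting $\ell$, a representation in degree $d_b$. It is compactly induced from a compact open subgroup. The higher cohomology of such a subgroup is killed by a fixed power of $\ell$. So the filtration splits $G_b(K)$-equivariantly, which proves (iii).
\end{proof}

\end{document}
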